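\documentclass[reqno,10pt]{amsart}
\usepackage{amssymb}
\renewcommand{\thesubsection}{\arabic{subsection}}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\newtheorem{Def}{Definition}
\newcommand\CC{\mathbb{C}}
\newcommand\ZZ{\mathbb{Z}}
\newcommand\HH{\mathbb{H}}
\newcommand\calC{\mathcal{C}}
\newcommand\p{\partial}
\newcommand\kap{\kappa}
\newcommand\eps{\varepsilon}
\newcommand\Vol{\operatorname{Vol}}
\newcommand\VolC{\operatorname{Vol}_{\CC}}
\newcommand\CS{\operatorname{CS}}
\newcommand\SL{\operatorname{SL}}
\newcommand\tr{\operatorname{tr}}
\newcommand\Tr{\operatorname{Tr}}
\newcommand\Str{\operatorname{Str}}
\newcommand\dist{\operatorname{dist}}
\newcommand\even{{\operatorname{even}}}
\newcommand\odd{{\operatorname{odd}}}
\newcommand\RE{\operatorname{Re}}
\newcommand\IM{\operatorname{Im}}

\begin{document}

\title{The Phase of the Torsion of a Hyperbolic 3-Manifold}
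\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $\rho_n$ be the $n$-dimensional symmetric power of the holonomy of a hyperbolic 3-manifold of finite volume. The absolute values of the Reidemeister torsions of the $\rho_n$ are known to determine the volume. We prove that their phases determine the Chern-Simons invariant. More generally, the complex volume of every boundary-unipotent representation is obtained as a limit from ratios of torsions. The proof extends the torsion to a holomorphic function of connections which need not be flat. As an application we establish the complexified volume formula for the twisted Alexander polynomials of all hyperbolic knots, and show that these polynomials converge, after normalization, to a Jacobi theta function of the cusp.

\smallskip\noindent{\bf R\'esum\'e.} {\bf La phase de la torsion d'une vari\'et\'e hyperbolique de dimension 3.} Nous montrons que les phases des torsions des puissances sym\'etriques de l'holonomie d\'eterminent l'invariant de Chern-Simons. Pour un n\oe ud hyperbolique, les polyn\^omes d'Alexander tordus correspondants convergent, apr\`es normalisation, vers une fonction th\^eta de Jacobi.
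\end{abstract}
\maketitle

\subsection*{Version fran\c caise abr\'eg\'ee}
Soit $M$ une vari\'et\'e hyperbolique de dimension 3 et de volume fini, et soit $\tau_n$ la torsion de Reidemeister de la puissance sym\'etrique de dimension $n$ de son holonomie. D'apr\`es M\"uller \cite{Mu12} et Menal-Ferrer et Porti \cite{MFP}, la croissance de $|\tau_n|$ d\'etermine le volume. Nous montrons que, quitte \`a tordre par un caract\`ere,
\[
 \frac{\tau_{n+2}\,\tau_{n-2}}{\tau_n^2}\ \longrightarrow\ \exp\Big(\frac2\pi\big(\Vol(M)+i\CS(M)\big)\Big).
\]
Une formule analogue donne le volume complexe de toute repr\'esentation unipotente au bord (Th\'eor\`eme~\ref{T:main}). Le cas des n\oe uds fait l'objet des Th\'eor\`emes~\ref{T:theta} et~\ref{T:knot}.

Suivant une id\'ee de Braverman et Kappeler \cite{BK}, nous d\'eduisons la phase du module au moyen d'une fonction holomorphe de la connexion. La variation de cette fonction est asymptotiquement un multiple entier de celle de la fonctionnelle de Chern-Simons, et le th\'eor\`eme de M\"uller montre que cet entier vaut $1$.

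\subsection{The torsion of the symmetric powers}\label{SS:torsion}
Let $M=\Gamma\backslash\HH^3$ be a connected oriented hyperbolic 3-manifold of finite volume, closed or not. We use the upper half-space coordinates $(z,y)$ and the orientation $d\RE z\wedge d\IM z\wedge dy$. Fix a lift $\rho:\Gamma\to\SL_2(\CC)$ of the holonomy and set $\rho_n=\operatorname{Sym}^{n-1}\rho$. After a conjugation, the elements of the group of a given cusp satisfy
\[
 \rho(\gamma)=\eps(\gamma)\begin{pmatrix}1&z(\gamma)\\0&1\end{pmatrix},\qquad \eps(\gamma)=\pm1 .
\]

Let $\beta$ be a representation of $\Gamma$, and let $(\calC,\p)$ be the cochain complex of a triangulated compact core of $M$ with coefficients in $\beta$. If it is acyclic, choose $\kap$ of degree $-1$ with $\p\kap+\kap\p=1$. The {\em torsion}
\begin{equation}\label{E:tau}
 \tau(\beta)\ :=\ \det\big(\p+\kap:\calC^\even\to\calC^\odd\big)^{-1}
\end{equation}
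is computed in the bases given by ordered, oriented lifts of the simplices. It is independent of $\kap$ and multiplicative in direct sums. A change of the triangulation or of the lifts multiplies it by $\det(\pm\beta(\gamma))$, where $\gamma$ and the sign do not depend on $\beta$, cf. \cite{Tur}. Hence, for $\alpha:\Gamma\to\SL_r(\CC)$ and $\psi:\Gamma\to\CC^*$, the ratio
\[
 T_n(\alpha,\psi)\ :=\ \frac{\tau(\rho_n\otimes\psi\otimes\alpha)}{\tau(\rho_n\otimes\psi)^r}
\]
has no indeterminacy, not even a sign. Throughout, $n$ tends to infinity through integers of a fixed parity. We make two assumptions.

\subsection*{Assumption I} The restriction of $\alpha$ to the group of each cusp is unipotent.

\subsection*{Assumption II} The character $\psi$ is trivial on the torsion of $H_1(M,\ZZ)$, and there is no cusp on whose group $\psi\,\eps^{n-1}$ has the form $\gamma\mapsto e^{bz(\gamma)}$, $b\in\CC$.

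\medskip
If $M$ is closed, one can take any $\alpha$ and $\psi=1$. For unitary $\psi$ the second condition says that $\psi\,\eps^{n-1}$ is non-trivial on every cusp. Such $\psi$ always exist, because $H^1(M,\mathbb R)$ restricts non-trivially to each cusp.

\subsection{Relationship with the complex volume}\label{SS:main}
Under Assumption~I, the flat bundle of $\alpha$ has a trivialization over each cusp in which the connection form is $A'dz+A''d\bar z$, with constant, commuting, strictly upper triangular matrices $A',A''$. As $\SL_r(\CC)$ is 2-connected, these trivializations extend over $M$. Let $A$ be the resulting traceless connection form, and set
\begin{equation}\label{E:vol}
 \VolC(A)\ :=\ \frac1{2i}\int_M\tr\Big(A\wedge dA+\frac23A\wedge A\wedge A\Big).
\end{equation}
Its class $\VolC(\alpha)\in\CC/4\pi^2i\ZZ$ is the {\em complex volume}, or Cheeger-Chern-Simons invariant, of $\alpha$. For the adjoint representation $\rho_3$ one has
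\begin{equation}\label{E:adj}
 \VolC(\rho_3)\ =\ 4\big(\Vol(M)+i\CS(M)\big),
\end{equation}
where $\CS(M)\in\mathbb R/\pi^2\ZZ$ is the Chern-Simons invariant, cf. \cite{Yos,Neu,GTZ}. We let \eqref{E:adj} fix the sign convention for $\CS(M)$.

The sign of the real part will matter when $M$ is closed, and can be checked as follows. In a unitary frame the Hermitian part of the connection form of $\rho$ is $\vartheta=\frac1{2y}\left(\begin{smallmatrix}dy&dz\\ d\bar z&-dy\end{smallmatrix}\right)$. So, for $\rho$, the integral in \eqref{E:vol} is a real number plus $-\frac43\int\tr\vartheta^3=2i\Vol(M)$.

\begin{Thm}\label{T:main}
Under Assumptions I and II, the representations $\rho_n\otimes\psi$ and $\rho_n\otimes\psi\otimes\alpha$ are acyclic for large $n$, and
\[
 T_n(\alpha,\psi)\ =\ \exp\Big(\frac{\VolC(\alpha)}{2\pi}\Big)+O(1/n),
\]
locally uniformly in $\psi$.
\end{Thm}

Since $\rho_n\otimes\rho_3=\rho_{n+2}\oplus\rho_n\oplus\rho_{n-2}$, the theorem gives in particular
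\begin{equation}\label{E:second}
 \lim_{n\to\infty}\frac{\tau(\rho_{n+2}\otimes\psi)\,\tau(\rho_{n-2}\otimes\psi)}{\tau(\rho_n\otimes\psi)^2}
 \ =\ \exp\Big(\frac2\pi\big(\Vol(M)+i\CS(M)\big)\Big).
\end{equation}
A second difference is needed here, because the argument of a single torsion is defined only modulo $2\pi$.

\subsection{Comparison with earlier results}
M\"uller \cite{Mu12} proved that $\log|\tau(\rho_n)|\sim n^2\Vol(M)/4\pi$ when $M$ is closed. Menal-Ferrer and Porti \cite{MFP} extended this to manifolds with cusps, and Goda \cite{Goda} deduced a volume formula for the twisted Alexander polynomials of knots at $t=1$. B\'enard, Dubois, Heusener, and Porti \cite{BDHP} proved such a formula on the whole unit circle.

These results concern absolute values. For closed $M$, Park \cite{Park1} expressed a power of the complex torsion through the complex volume, $\eta$-invariants, and a product over closed geodesics. His formula for manifolds with cusps \cite{Park2}, in which modular factors of the cusps appear, is again an equality of absolute values. The question whether the volume formula for knots can be complexified was recently studied by Aso \cite{Aso} for knots with at most six crossings.

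Formula \eqref{E:second} and Theorem~\ref{T:knot} answer this question for all hyperbolic knots. Theorem~\ref{T:main} also applies to representations unrelated to the holonomy. For example, it recovers the Chern-Simons invariant of every flat $SU(r)$-connection on a closed hyperbolic 3-manifold. Theorem~\ref{T:theta} gives the limiting shape of the twisted Alexander polynomials on all of $\CC^*$.

Our starting point is the idea of Braverman and Kappeler \cite{BK} to regard the complex torsion as a holomorphic function of a non-unitary connection, and then to read off its phase from its absolute value. On flat connections this leaves an unknown constant on each connected component. To pass between components we extend the torsion to connections which are not flat.

The other ingredients have the following sources. That torsion becomes local for large $n$ is the principle of Bismut, Ma, and Zhang \cite{BMZ}. That the determinant of a massive operator in dimension three produces a Chern-Simons term is known in physics as the parity anomaly \cite{Red,CL}, and \S\ref{SS:theta} is modeled on the anomaly inflow of \cite{CH}. The sum over quadruples in \S\ref{SS:variation} is a pairing of the kind used by Connes and Moscovici \cite{CM}.

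\subsection{A convenient choice of the triangulation}\label{SS:triang}
Choose disjoint embedded cusps $\{y>y_0\}$. Let $h=\log(y/y_0)$ on them and $h=0$ elsewhere, and put $X=\{h\le4\}$. Fix $\delta\le1/100$ such that all balls of radius $100\delta$ centered in $X$ are embedded in $M$.

Fix a smooth triangulation of $X$ and order its vertices. This identifies each 3-simplex with $\{1\ge t_1\ge t_2\ge t_3\ge0\}$. Subdivide it by the planes $t_i\in\frac1n\ZZ$ and $t_i-t_j\in\frac1n\ZZ$. The new triangulation has $O(n^3)$ simplices. They are uniformly bi-Lipschitz to standard simplices in the {\em rescaled metric}, in which lengths are multiplied by $n$. We label the simplices by their barycenters.

Let $E_n$ be the flat bundle of $\rho_n$. We give it the metric which over $\HH^3$ is $\SL_2(\CC)$-invariant. Its connection is $\nabla^u+\vartheta_n$, where $\nabla^u$ is unitary and $\vartheta_n$ is Hermitian and parallel. The values $J_1,J_2,J_3$ of $\vartheta_n$ on an orthonormal frame $e_1,e_2,e_3$ are, up to sign, the spin matrices of size $n$. Thus
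\begin{equation}\label{E:spin}
 \sum J_i^2=\frac{n^2-1}4,\qquad \|J_i\|=\big\|[J_i,J_j]\big\|=\frac{n-1}2\quad(i\ne j).
\end{equation}
In particular, parallel transport over distances $O(1/n)$ is uniformly bounded.

From now on $\calC=\bigoplus_x(E_n)_x$ is the complex of simplicial cochains with values in $E_n$, so that $\dim\calC=O(n^4)$. A quantity is {\em negligible} if it is $O(n^{-N})$ for every $N$. A matrix $b=(b_{xx'})$ on $\calC$ is {\em local} if $b_{xx'}=0$ for $\dist(x,x')>6\delta$, and
\[
 \|b_{xx'}\|\ \le\ C_N\big(1+n\dist(x,x')\big)^{-N}\qquad\text{for every }N .
\]
Constants never depend on $n$. Local matrices have bounded norm by the Schur test. The coboundary $\p$ is local.

Let $I$ be the integration of $E_n$-valued forms over simplices. Let $W$ be the Whitney map \cite[Ch.~IV]{Wh} of a smooth partition of unity subordinate to the open stars of the vertices. Both are chain maps, and $IW=1$. To choose the partition, take the barycentric coordinates $b_v$, smooth the functions $\max(b_v-\frac18,0)$ with a radial kernel whose radius is a small multiple of $1/n$, and normalize. (Near $\partial X$, first extend these functions to be constant in $y$.) Then, for a unit vector $e\in(E_n)_x$, the form $We$ is supported within $O(1/n)$ of $x$, and all its derivatives are uniformly bounded in the rescaled metric.

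\subsection{An approximate contraction}
Let $D=d+d^*$ act on $E_n$-valued forms on $\HH^3$. Fix an even function $\phi$ with $\phi(0)=1$ and $\hat\phi\in C_c^\infty(-1,1)$, and set
\[
 S:=\phi(\delta D),\qquad K:=d^*\,\frac{1-\phi(\delta D)}{D^2}.
\]
Then $dK+Kd=1-S$. By finite propagation speed, $K$ and $S$ enlarge supports by at most $\delta$. They are $\SL_2(\CC)$-invariant, so they act on forms on $M$.

\begin{Lem}\label{L:K}
Let $e\in(E_n)_x$ be a unit vector, $h(x)\le7/2$. Then $SWe$ is negligible and, for the rescaled pointwise norm,
\[
 |KWe\,(x')|\ \le\ C_N\big(1+n\dist(x,x')\big)^{-N}\qquad\text{for every }N.
\]
\end{Lem}

\begin{proof}
Put $c_i=e^i\wedge{}-\iota_{e_i}$ and $\hat c_i=e^i\wedge{}+\iota_{e_i}$. Then $D=\sum c_i\nabla^u_{e_i}+H$, where $H=\sum\hat c_iJ_i$. The two summands are symmetric. They anticommute, since $H$ is parallel and anticommutes with the $c_i$. As in \cite{MM}, it follows from \eqref{E:spin} that for large $n$
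\[
 D^2\ \ge\ H^2\ =\ \sum J_i^2+\sum_{i<j}\hat c_i\hat c_j[J_i,J_j]\ \ge\ \frac{n^2-1}4-\frac{3(n-1)}2\ \ge\ \frac{n^2}{16}.
\]

Now pass to the rescaled metric, and let $D$ and $d^*$ refer to it. Then $|D|\ge1/4$, $S=\phi(\delta nD)$, and $K=d^*f_n(D)$, where
\[
 f_n(\lambda)=\chi(\lambda)\big(1-\phi(\delta n\lambda)\big)\lambda^{-2}.
\]
Here $\chi$ is a fixed even smooth function which vanishes near $0$ and equals $1$ for $|\lambda|\ge1/4$. The norm of $S$ is negligible. Each derivative of $f_n$ is bounded in $L^1$, so $|\hat f_n(t)|\le C_N(1+|t|)^{-N}$.

The norms $\|D^kWe\|_{L^2}$ are bounded for each $k$. Write $f_n(D)$ as an integral of $e^{itD}$ and use finite propagation speed, as in \cite{CGT}. We find that the $L^2$-norm of $D^kf_n(D)We$ on a unit ball at distance $R$ from $x$ is $O((1+R)^{-N})$.

Finally, $D^2$ differs from the connection Laplacian by a bounded parallel endomorphism, and the curvature of $\nabla^u$ is bounded and parallel. So the elliptic and Sobolev inequalities on unit balls hold with constants independent of $n$ and of the rank. They give the pointwise bounds.
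\end{proof}

Let $\theta$ be a smooth function of $h$, equal to $1$ for $h\le2$ and to $0$ for $h\ge3$. Set
\[
 \kap:=I\theta KW,\qquad u:=(\p+\kap)|_{\calC^\even},\qquad v:=(\p+\kap-\kap^3)|_{\calC^\odd}.
\]
These matrices are local. If $\p\kap+\kap\p$ were equal to $1$, then $\kap^2$ would commute with $\p$, and $v$ would be the inverse of $u$, because $\calC$ lies in degrees $0,\dots,3$. By Lemma~\ref{L:K}, the same computation shows that
\begin{equation}\label{E:uv}
 \text{the rows of }\ vu-1\ \text{ and }\ uv-1\ \text{ with }h\le3/2\ \text{ are negligible.}
\end{equation}

Near $\partial X$ we use a different contraction. On a cusp, trivialize $E_n$ by the frame $\operatorname{Sym}^{n-1}\left(\begin{smallmatrix}1&z\\0&1\end{smallmatrix}\right)$. Sections become functions with multipliers $\eps^{n-1}$, and the metric of $E_n$ depends on $y$ only. As the frame is holomorphic, the connection form is a constant matrix times $dz$. Let $\Lambda\subset\CC$ be the discrete set of those $c_0$ for which $\exp(\bar c_0z-c_0\bar z)$ has multipliers $\eps^{n-1}$. These exponentials form a basis of eigenfunctions of $\p_{\bar z}$, and $\Lambda=-\Lambda$.

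\begin{Def}
A connection form $A\in\Omega^1(M,\mathfrak{gl}_r(\CC))$ is {\em admissible} if on each cusp $A=A'dz+A''d\bar z$, where $A',A''$ are constant commuting matrices and $A''$ has no eigenvalue in $\Lambda$.
\end{Def}

Thus $A$ is flat on the cusps and arbitrary elsewhere. Let $d_A$ be the covariant differential on $E_n\otimes\CC^r$, and let $\iota$ be the contraction with $\p/\p\bar z$. On a cusp, $d_A\iota+\iota d_A=\p_{\bar z}+A''$ is invertible on every horospherical torus. Hence
\[
 N_A:=\iota\,(\p_{\bar z}+A'')^{-1}\qquad\text{satisfies}\qquad d_AN_A+N_Ad_A=1.
\]
The inverse is the convolution along these tori with an integrable kernel which depends only on $A''$ and the parity of $n$. So $N_A$ is uniformly bounded on $X$ in the sup norm of the original metric.

\subsection{The torsion as a holomorphic function on the space of connections}
Let $A$ be admissible. For nearby points let $P_{xx'}$ be the parallel transport of $d+A$ from $x'$ to $x$ along the geodesic. For a local matrix $b$ set
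\[
 b^A:=(b_{xx'}\otimes P_{xx'}).
\]
Wherever $A$ is flat, local flat frames define twisted operators $I_A,W_A,K_A,S_A$, and $b\mapsto b^A$ respects the products that occur below. Define
\begin{gather*}
 \kap'_A:=I_A\big((1-\theta)N_A+d\theta\wedge N_AK_A\big)W_A,\qquad \kap_A:=\kap^A+\kap'_A,\\
 u_A:=\p^A+\kap_A:\ \calC^\even\otimes\CC^r\longrightarrow\calC^\odd\otimes\CC^r .
\end{gather*}
Since the Euler characteristic of $X$ vanishes, $u_A$ is a square matrix. We compute $\det u_A$ using unimodular bases of the fibers of $E_n$ and the standard basis of $\CC^r$. It depends holomorphically on $A$.

All estimates below are uniform when $A$ ranges over a compact part of a finite dimensional smooth family. The matrix $\kap_A$ and its derivatives in $A$ are bounded by a power of $n$, and $\kap_A$ changes $h$ by at most $2\delta$.

Where $A$ is flat, $\kap_A=I_AQW_A$ with $Q=\theta K_A+(1-\theta)N_A+d\theta\wedge N_AK_A$. The commutator of $d_A$ with $N_AK_A$ equals $K_A-N_A+N_AS_A$, and therefore
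\begin{equation}\label{E:Q}
 d_AQ+Qd_A\ =\ 1-\theta S_A-d\theta\wedge N_AS_A .
\end{equation}
So the rows of $\p^A\kap_A+\kap_A\p^A-1$ with $h\ge1/4$ are negligible, and all rows are negligible if $A$ is flat. The diagonal entries are negligible for every $A$, because $P_{xx'}P_{x'x}=1$. The same holds for the derivatives of the diagonal entries in $A$.

Let $v_A$ have the rows of $v^A$ where $h\le1$, and those of $\p^A+\kap_A-\kap_A^3$ where $h>1$. The two prescriptions agree for $1/2\le h\le3/2$. Put $Z_A:=v_Au_A-1$. Its rows with $h\ge1/2$ are negligible. By \eqref{E:uv}, the other rows are given, up to a negligible error, by
\begin{equation}\label{E:Z}
 (Z_A)_{x_0x_2}=\sum_{x_1}v_{x_0x_1}u_{x_1x_2}\otimes\big(P_{x_0x_1}P_{x_1x_2}-P_{x_0x_2}\big).
\end{equation}

\begin{Prop}\label{P:flat}
For large $n$ the matrix $u_A$ is invertible, and $\|Z_A\|=O(n^{-2})$. If $A$ is flat with monodromy $\beta$, then $\rho_n\otimes\beta$ is acyclic for large $n$, and
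\[
 \tau(\rho_n\otimes\beta)\,\det u_A\ =\ C_n(\tr A)\,\big(1+\text{\rm negligible}\big).
\]
Here $C_n(\tr A)\ne0$ depends on $A$ only through $\tr A$, and $C_n(0)=1$.
\end{Prop}

\begin{proof}
The bracket in \eqref{E:Z} is bounded by a multiple of the squared diameter of $\{x_0,x_1,x_2\}$. As $u$ and $v$ are local, $\|Z_A\|=O(n^{-2})$. Hence $u_A^{-1}=(1+Z_A)^{-1}v_A$ exists and is bounded by a power of $n$.

If $A$ is flat, then $\p^A$ is the twisted coboundary and $\p^A\kap_A+\kap_A\p^A=1+Y$, where $Y$ is a negligible chain map. So $\kap_A(1+Y)^{-1}$ is an exact contraction. Substituting it for $\kap_A$ multiplies the determinant by $1$ plus a negligible quantity. The factor $C_n$ compares our bases with those of \eqref{E:tau}. It is a product of determinants of parallel transports of $A$.
\end{proof}

\subsection{Variation of the determinant}\label{SS:variation}
Consider a smooth path of admissible connections $A$, with curvature $F$. A dot denotes the derivative along the path, and $\Str$ is the alternating sum of the traces on the spaces $\calC^q\otimes\CC^r$.

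\begin{Prop}\label{P:var}
There exist numbers $m_n\in\CC$, independent of $A$ and $r$, and polynomial functions $q_n(A)$, vanishing on flat connections, such that whenever $\tr\dot A=0$,
\begin{equation}\label{E:var}
 \big(\log\det u_A-q_n(A)\big)^{\textstyle\cdot}\ =\ \Str\big(\kap'_A\,\dot\p^A\big)+\frac{i\,m_n}{2\pi}\int_M\tr(F\wedge\dot A)+O(1/n).
\end{equation}
\end{Prop}

We first prepare a summation over quadruples. Let $f(x_0,x_1,x_2,x_3)$ be a bounded function of four nearby points which vanishes unless $h(x_i)\le1/2$ for all $i$. Set
\[
 \langle f\rangle\ :=\ \sum_{x_0,\dots,x_3}\tr\big(v_{x_0x_1}u_{x_1x_2}v_{x_2x_3}u_{x_3x_0}\big)\,f(x_0,x_1,x_2,x_3),
\]
and write $f\sim g$ if $\langle f-g\rangle=O(1/n)$. Let $\ell$ be the diameter of the quadruple. We use three rules.
\begin{enumerate}
\item[\textbf{(S1)}] If $f=O(\ell^5)$, then $f\sim0$. Indeed, there are $O(n^3)$ points $x_0$, the fibers have dimension $n$, and $u,v$ are local.
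\item[\textbf{(S2)}] $\langle f\rangle$ is unchanged by the shift $(x_0,x_1,x_2,x_3)\mapsto(x_2,x_3,x_0,x_1)$.
\item[\textbf{(S3)}] If $f$ depends on only three of the points, and vanishes when two of these coincide, then $\langle f\rangle$ is negligible. To see this, sum over the fourth point and use \eqref{E:uv}.
\end{enumerate}

Put $a=\dot A$. Near a quadruple we use Klein coordinates centered at $x_0$, in which geodesic simplices are affine. We also use the radial gauge at $x_0$ for the current connection; this change of gauge is not differentiated along the path. Then $A=O(\ell)$, and so
\begin{equation}\label{E:radial}
 dA=F+O(\ell^2),\qquad dF=O(\ell),\qquad da=\dot F+O(\ell).
\end{equation}
Denote by $a_{ij}$, $F_{ijk}$, $\dot F_{ijk}$ the integrals over the oriented geodesic simplices $[ij]$ and $[ijk]$ spanned by the corresponding points.

\begin{Lem}\label{L:local}
There is a quadratic form $Q_x$ in $F(x_0)$, with coefficients depending only on the quadruple $x$, such that
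\[
 \tr(F_{012}\,a_{03})\ \sim\ \int_{[0123]}\tr(F\wedge a)+\big(Q_x(F)\big)^{\textstyle\cdot}.
\]
\end{Lem}

\begin{proof}
We omit the symbol $\tr$. Every term below contains a factor $F$, so it has the required support. The radial gauges at two vertices differ by a constant matrix times $1+O(\ell^2)$. Moving the center of the gauge therefore changes each term by $O(\ell^5)$, which allows us to apply (S2) and (S3).

Let $\xi_i(p)$ be the integral of $a$ along the geodesic from $x_i$ to $p$. By Stokes' formula, \eqref{E:radial}, and (S3) for the three faces through $x_0$,
\[
 \int_{[0123]}F\wedge d\xi_0\ \sim\ \int_{[123]}F\,\xi_0 .
\]
The difference $a_{01}+\xi_1(p)-\xi_0(p)$ is the integral of $da$ over the triangle $[x_0,x_1,p]$. Up to $O(\ell^3)$ it is an affine function of $p$, with mean value $\frac13(\dot F_{012}+\dot F_{013})$ on $[123]$. Also $\int_{[123]}F\xi_1\sim0$ by (S3). Hence
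\begin{equation}\label{E:stokes}
 \int_{[0123]}F\wedge a\ \sim\ F_{123}\,a_{01}+R,
\end{equation}
where
\[
 R=-\tfrac13F_{123}\big(\dot F_{012}+\dot F_{013}\big)+\int_{[0123]}F\wedge(a-d\xi_0).
\]

We have $F_{013}=F_{012}+F_{023}-F_{123}+O(\ell^4)$ and $a_{23}=a_{03}-a_{02}+\dot F_{023}+O(\ell^3)$. Using (S2) and then (S3), we get
\begin{equation}\label{E:shift}
 F_{123}\,a_{01}\ \sim\ F_{013}\,a_{23}\ \sim\ F_{012}\,a_{23}\ \sim\ F_{012}\,a_{03}+F_{012}\dot F_{023}.
\end{equation}

It remains to study $R+F_{012}\dot F_{023}$. This expression is $O(\ell^4)$, so by (S1) we may replace $F$ and $\dot F$ by their values at $x_0$. We may likewise replace $(a-d\xi_0)(p)$ by $\frac12\iota_p\dot F$, where $p$ is the position vector. Put
\[
 f_1=F_{023},\quad f_2=F_{031},\quad f_3=F_{012},\qquad \{ij\}=f_i\dot f_j-f_j\dot f_i .
\]
Then $F_{123}=f_1+f_2+f_3$. Integration over the standard simplex gives
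\[
 R=-\tfrac13(f_1+f_2+f_3)(\dot f_3-\dot f_2)+\tfrac1{12}\big(\{12\}+\{23\}+\{31\}\big).
\]
Thus the part of $R+F_{012}\dot F_{023}$ which is antisymmetric in $(F,\dot F)$ equals
\[
 \tfrac34\{31\}+\tfrac14\big(\{12\}-\{23\}\big)
 =\tfrac34\big(F_{012}\dot F_{023}-F_{023}\dot F_{012}\big)-\tfrac14\big(F_{123}\dot F_{013}-F_{013}\dot F_{123}\big).
\]
Up to $O(\ell^5)$, both brackets on the right change sign under the shift (S2). So this part is $\sim0$. The symmetric part is the derivative of a quadratic form in $F(x_0)$. The lemma now follows from \eqref{E:stokes} and \eqref{E:shift}.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{P:var}]
Since $\dot P_{xx'}=O(\dist(x,x'))$, it follows from \eqref{E:Z} that $\|Z_Av_A\dot u_A\|=O(n^{-3})$. We have $(1+Z_A)^{-1}=1-Z_A+(1+Z_A)^{-1}Z_A^2$ and $\dim\calC=O(n^4)$. Therefore
\begin{equation}\label{E:two}
 \Tr(u_A^{-1}\dot u_A)\ =\ \Tr(v_A\dot u_A)-\Tr(Z_Av_A\dot u_A)+O(1/n).
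\end{equation}

For degree reasons, the first term on the right is the trace of $\p^A\dot\kap_A+\kap_A\dot\p^A$ on even cochains. Let $t_q$ be the trace of $\p^A\kap_A$ in degree $q$. Then $t_0=0$, and $\dot t_q+\dot t_{q+1}$ is negligible by the remarks after \eqref{E:Q}. So each $\dot t_q$ is negligible. Hence we may replace $\p^A\dot\kap_A$ by $-\dot\p^A\kap_A$, and the first term becomes $\Str(\kap_A\dot\p^A)$. The summand $\kap^A$ contributes nothing to it, since
\[
 \tr(P_{xx'}\dot P_{x'x})=(\log\det P_{x'x})^{\textstyle\cdot}=0 .
\]

By \eqref{E:Z}, the second trace in \eqref{E:two} equals $\langle f\rangle$ up to a negligible error, where
\[
 f=\tr\big((P_{x_0x_1}P_{x_1x_2}-P_{x_0x_2})\,P_{x_2x_3}\,\dot P_{x_3x_0}\big).
\]
In the radial gauge the three factors are $F_{012}+O(\ell^4)$, $1+O(\ell^2)$, and $-a_{03}$. So $-f\sim\tr(F_{012}a_{03})$. We apply Lemma~\ref{L:local} and set $q_n(A)=\langle Q_x(F)\rangle$.

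Finally, fix a 3-form $\Omega_0$ of integral $1$ supported in $\{h=0\}$, and define $m_n$ by
\begin{equation}\label{E:m}
 \Big\langle\int_{[0123]}\Omega_0\Big\rangle\ =\ \frac{i\,m_n}{2\pi}.
\end{equation}
Every 3-form $\Omega$ supported in $\{h=0\}$ equals $(\int\Omega)\,\Omega_0+d\Omega'$, where $\Omega'$ has compact support in the connected open set $\{h<1/4\}$. The contribution of $d\Omega'$ is negligible by Stokes' formula and (S3). Taking $\Omega=\tr(F\wedge a)$ we obtain \eqref{E:var}.
\end{proof}

\subsection{Comparison with the Ray-Singer torsion}
We now prove Theorem~\ref{T:main}. Let $A$ be a connection form for $\alpha$ as in \S\ref{SS:main}. Write $\psi(\gamma)=\exp\int_\gamma\omega$, where $\omega$ is a closed form which is a constant combination of $dz$ and $d\bar z$ on each cusp. Assumption~II says that the coefficient of $d\bar z$ is not in $\Lambda$. So the connections $\omega+sA$, $0\le s\le1$, are admissible.

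Along this path, in the rows and columns that belong to a cusp, the matrices $\kap'$ and $\dot\p$ are respectively upper triangular and strictly upper triangular in the factor $\CC^r$. Hence the supertrace in \eqref{E:var} vanishes. Both ends of the path are flat, and
\[
 \int_0^1ds\int_M\tr\big((s\,dA+s^2A\wedge A)\wedge A\big)=i\VolC(A).
\]
Propositions~\ref{P:flat} and~\ref{P:var} give the acyclicity and the formula
\begin{equation}\label{E:level}
 T_n(\alpha,\psi)\ =\ \exp\Big(\frac{m_n\VolC(A)}{2\pi}+O(1/n)\Big).
\end{equation}
Thus a single number governs both the absolute value and the phase. It remains to find it.

\begin{Lem}\label{L:one}
$m_n=1+O(1/n)$.
\end{Lem}

\begin{proof}
Suppose first that $M$ is closed. Apply \eqref{E:level} with $\psi=1$ and $A=g^{-1}dg$, where $g:M\to SU(2)$ has degree one. Then $\alpha$ is trivial, so $T_n=1$, while $\VolC(A)=\pm4\pi^2i$. It follows that $m_n=k_n+O(1/n)$ with $k_n\in\ZZ$.

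M\"uller's formula for the Ray-Singer torsion \cite[\S8]{Mu12}, combined with its equality to the Reidemeister torsion \cite{Mu93}, states that for large $n$
\[
 \log\Big|\frac{\tau(\rho_{n+2})}{\tau(\rho_n)}\Big|\ =\ \frac{n+1}\pi\Vol(M)-\sum_\gamma\log\big|1-\lambda_\gamma^{-n-1}\big|.
\]
Here $\gamma$ runs over the primitive conjugacy classes of $\Gamma$, and $\lambda_\gamma$ is the eigenvalue of $\rho(\gamma)$ with $|\lambda_\gamma|>1$. The sum tends to $0$. So $\log|T_n(\rho_3,1)|$ tends to $\frac2\pi\Vol(M)$. By \eqref{E:adj} and \eqref{E:level}, the same quantity equals $\frac2\pi k_n\Vol(M)+O(1/n)$. Hence $k_n=1$ for large $n$.

For general $M$ we use that $m_n$ is determined locally. Choose a small ball $U\subset\{h=0\}$ inside a simplex of the initial triangulation. Embed it, isometrically and preserving the orientation, in a closed hyperbolic 3-manifold $M'$. Equally oriented embeddings of a closed ball in $M'$ are ambient isotopic. So $M'$ has an ordered smooth triangulation in which $U$ lies inside one simplex and has the same coordinates $t_1,t_2,t_3$ as in $M$.

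Use the same $\delta$, $\phi$, and smoothing kernel for both manifolds. Take $\Omega_0$ supported in the interior of $U$; this changes $m_n$ negligibly. Since $u$ and $v$ are local, the sums \eqref{E:m} for $M$ and $M'$ differ by a negligible amount.
\end{proof}

This completes the proof of Theorem~\ref{T:main}.

\subsection{Application: The theta function of a knot}\label{SS:theta}
Let $M$ be the complement of a hyperbolic knot in $S^3$. Choose the lift $\rho$ for which the meridian has trace $2$. The longitude has trace $-2$ by \cite{Cal}. Normalize $z$ and orient these curves so that the longitude acts by $z\mapsto z+1$ and the meridian by $z\mapsto z+\nu$, with $\IM\nu>0$. Let $\psi_t$ send the meridian to $t\in\CC^*$.

The {\em twisted Alexander polynomial} is the Laurent polynomial $\Delta_n(t)=\tau(\rho_n\otimes\psi_t)$, cf. \cite{Wada,BDHP}. We compute it with the same choices for all $n$. By duality \cite{FKK} there is an integer $k$, depending on $n$, such that the entire function
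\[
 D_n(s):=e^{ks/2}\Delta_n(e^s)\qquad\text{satisfies}\qquad D_n(-s)=\pm D_n(s).
\]
For $j=0,1$ consider the Jacobi theta function
\[
 \Theta_j(s)\ :=\ \sum_{k\in\ZZ+j/2}e^{\pi ik}\,e^{\pi i\nu k^2}\,e^{ks}.
\]
Its zeros are simple and form the set $2\pi i\big(\ZZ+\nu(\ZZ+\frac{j-1}2)\big)$. Let $j\equiv n \pmod 2$. Then Assumption~II holds for $\psi_{e^s}$ exactly when $\Theta_j(s)\ne0$.

\begin{Thm}\label{T:theta}
There are numbers $\lambda_n\ne0$ such that $\lambda_nD_n(s)=\Theta_j(s)+O(1/n)$, uniformly on compact subsets of $\CC$.
\end{Thm}

\begin{proof}
Choose 1-forms $\omega_1,\omega_2$ on $M$ which equal $dz,d\bar z$ on the cusp and whose difference is closed. This is possible because $dz-d\bar z$ has period zero along the longitude. Consider the admissible connections
\[
 A=\operatorname{diag}(\omega,-\omega),\qquad\omega=b\,\omega_1+c\,\omega_2,\qquad(b,c)\in\CC\times(\CC\setminus\Lambda).
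\]
We view \eqref{E:var} as an equality of holomorphic 1-forms in $(b,c)$, and denote the supertrace term by $\sigma_n$. The left hand side is closed, and Cauchy's estimates allow us to differentiate the error. By Stokes' formula,
\[
 \int_X(d\omega_1\wedge\omega_2-d\omega_2\wedge\omega_1)=\int_{\partial X}dz\wedge d\bar z=-2i\IM\nu .
\]
Hence Lemma~\ref{L:one} gives
\begin{equation}\label{E:dsigma}
 d\sigma_n\ =\ -\frac{2\IM\nu}\pi\,db\wedge dc+O(1/n).
\end{equation}
We shall see that this equation determines $\sigma_n$.

Let $g_c(w)$ be the convolution kernel of $(\p_{\bar z}+c)^{-1}$, and set $G(w)=e^{bw+c\bar w}g_c(w)$. This function is meromorphic in $w$, with principal part $1/\pi w$ at $0$. Replacing $(b,c)$ by $(-b,-c)$ turns $G(w)$ into $-G(-w)$. Write
\[
 G(w)+G(-w)\ =\ \sum_{k\ \even}\gamma_k(b,c)\,w^k .
\]

Only the entries of $\kap'_A$ between incident simplices occur in $\sigma_n$. Near such a pair, remove the connection $\pm\omega$ by the gauge transformation $e^{\pm(bz+c\bar z)}$. Then $I_A,W_A,K_A$ become untwisted, and the kernel of $N_A$ becomes $\iota\,G(w)$ or $-\iota\,G(-w)$. The entry of $\dot\p^A$ becomes that of $\p$ times $\pm\int\dot\omega$, the integral being taken between the two barycenters. Consequently
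\[
 \sigma_n\ =\ L_n'\big(G(w)+G(-w)\big)\,db+L_n''\big(G(w)+G(-w)\big)\,dc,
\]
where $L'_n,L''_n$ are linear functionals independent of $(b,c)$. They act on functions on a fixed small disc about $0$. By Lemma~\ref{L:K} there is an integer $p$ such that, for every $N$, their values on a function $f$ are at most $C_N\,n^p\sup_w|f(w)|(1+n|w|)^{-N}$. So the Taylor remainder of order $p+1$ contributes $O(1/n)$, and there are constants $L'_{n,k},L''_{n,k}$ with
\begin{equation}\label{E:sigma}
 \sigma_n\ =\ \sum_{k\le p,\ k\ \even}\gamma_k(b,c)\big(L'_{n,k}\,db+L''_{n,k}\,dc\big)+O(1/n).
\end{equation}

The Fourier series of $g_c$ shows that $\gamma_k$ has a simple pole at each $c=c_0\in\Lambda$, with residue $2(b+\bar c_0)^k/(k!\IM\nu)$. Also $\p_bG=wG$, whence $\p_b\gamma_0=2/\pi$. It follows that the functions $\p_c\gamma_k$ and $\p_b\gamma_k$, for $k$ even, are linearly independent. Indeed, in a linear relation the double poles eliminate all $\p_c\gamma_k$, and then the simple poles eliminate all $\p_b\gamma_k$ with $k>0$.

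Now substitute \eqref{E:sigma} in \eqref{E:dsigma}. We find that $L''_{n,0}=-\IM\nu+O(1/n)$, and that all other coefficients are $O(1/n)$. Thus
\begin{equation}\label{E:limit}
 \sigma_n\ =\ -\IM\nu\cdot\gamma_0\,dc+O(1/n).
\end{equation}

Restrict to the line $b=-c=s/(2i\IM\nu)$. On it $A$ is flat, with monodromy $\psi_{e^s}\oplus\psi_{e^{-s}}$. Moreover $G(w+1)=(-1)^{j-1}G(w)$ and $G(w+\nu)=e^sG(w)$. These multipliers and the poles determine $G$, so
\[
 G(w)=2i\,\frac{\Theta_1'(0)\,\Theta_j(2\pi iw-s)}{\Theta_1(2\pi iw)\,\Theta_j(-s)},\qquad\gamma_0=-4i\,\frac{\Theta_j'(s)}{\Theta_j(s)}.
\]
By Propositions~\ref{P:flat} and~\ref{P:var} and by \eqref{E:limit},
\[
 2\,d\log D_n(s)\ =\ d\log\big(\Delta_n(e^s)\Delta_n(e^{-s})\big)\ =\ 2\,d\log\Theta_j(s)+O(1/n),
\]
locally uniformly away from the zeros of $\Theta_j$. Integration from a fixed point proves the theorem there. The maximum principle extends it across the zeros.
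\end{proof}

In particular, the polynomials $\Delta_n$ detect the shape of the cusp. If $D_n(s)=\sum a_{n,k}e^{ks}$, then
\[
 \frac{a_{n,1}}{a_{n,0}}\to-e^{\pi i\nu}\quad(n\text{ even}),\qquad\frac{a_{n,3/2}}{a_{n,1/2}}\to-e^{2\pi i\nu}\quad(n\text{ odd}).
\]
For the figure-eight knot $\nu=i/(2\sqrt3)$, and these limits are about $-0.404$ and $-0.163$. The polynomials $\Delta_4$ and $\Delta_5$ listed in \cite{Goda} already give $-8/18\approx-0.444$ and $-10/53\approx-0.189$.

\subsection{Application: Phase of the twisted Alexander polynomial}
We can now complexify the volume formula of Goda.

\begin{Thm}\label{T:knot}
Let $M$ be the complement of a hyperbolic knot. Let $t=e^s$, where either $\Theta_j(s)\ne0$ or $t=1$. This includes every $t$ on the unit circle. Then, for $n\equiv j \pmod 2$,
\[
 \frac{\Delta_{n+2}(t)\,\Delta_{n-2}(t)}{\Delta_n(t)^2}\ =\ \exp\Big(\frac2\pi\big(\Vol(M)+i\CS(M)\big)\Big)+O(1/n).
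\]
For $t=1$ and $n$ odd, the left hand side means the value at a removable singularity.
\end{Thm}

\begin{proof}
If $\Theta_j(s)\neq0$, this is Theorem~\ref{T:main} for $\alpha=\rho_3$. Since $\Theta_0(0)\ne0$, only the case $j=1$, $s=0$ remains. By Theorem~\ref{T:theta} and Rouch\'e's theorem, for large odd $n$ the function $D_n$ has exactly one zero, a simple one, in a fixed small disc about $0$. As $D_n(-s)=\pm D_n(s)$, this zero is $s=0$. So the quotient is holomorphic in the disc. The estimate holds uniformly on the boundary circle, and hence at the center.
\end{proof}

Taking absolute values and summing twice, we get $\log|\Delta_n(t)|=\frac{n^2}{4\pi}\Vol(M)+O(n\log n)$ whenever $\Theta_j(s)\ne0$. This extends the asymptotic formula of \cite{BDHP} beyond the unit circle.

\end{document}
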